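\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\eps}{\varepsilon}

\title{$4$-Coloring on $H$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{$4$-Coloring} asks whether the vertices of a graph can be partitioned into four stable sets. Its complexity on $H$-free graphs is known for every connected graph $H$, but it has remained open for infinitely many disjoint unions of paths, such as $P_4+P_2$, $P_5+P_2$ and $P_6+P_1$. We complete the classification into quasi-polynomial and $\NP$-complete cases. The problem can be solved in time $n^{O_H(\log^2 n)}$ if $H$ is an induced subgraph of $rP_4$, of $P_5+P_3+rP_1$ or of $P_6+rP_2$ for some $r$, and it is $\NP$-complete for every other $H$. The same holds for \textsc{$4$-Precoloring Extension}.

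The algorithms build on the branching with which Galby, de Lima, Munaro and Nikabadi construct $H$-amiable families. We give a version of it in which every step colors a vertex. It reduces the problem to instances in which every small configuration has many copies whose colors do not interact.
\end{abstract}

\section{Introduction}

\textsc{$k$-Coloring} is the problem of deciding whether the vertices of a graph can be colored from $[k]=\{1,\dots,k\}$ so that adjacent vertices get different colors. In \textsc{List $k$-Coloring}, each vertex $v$ must moreover get a color from a given list $L(v)\subseteq[k]$. We study the case $k=4$, together with the following problem, which lies between the two.

\begin{center}
\fbox{\parbox{0.9\textwidth}{
\textsc{$4$-Precoloring Extension}\\
\textbf{Input:} A graph $G$ and a $4$-coloring of an induced subgraph of $G$.\\
\textbf{Task:} Decide whether this coloring extends to a $4$-coloring of $G$.}}
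\end{center}

A graph is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$. We write $P_t$ for the $t$-vertex path, $G+H$ for the disjoint union of $G$ and $H$, and $rH$ for the union of $r$ disjoint copies of $H$. Classifying \textsc{$k$-Coloring} on $H$-free graphs is a long-standing open problem; see the survey \cite{GJPS} and the discussions in \cite{CHS,KMMNPS}. For $k\ge3$, the problem is $\NP$-complete unless $H$ is a \emph{linear forest}, that is, a disjoint union of paths \cite{EHK,Hol,LG}.

For $k=3$, every linear forest gives a quasi-polynomial case, by a theorem of Pilipczuk, Pilipczuk and Rz\k{a}\.zewski \cite{PPR}. For $k\ge5$, the results of \cite{CHS,CHSZ,CGKP,HLS,Hua} left only certain induced subgraphs of $P_4+rP_3$, and Rz\k{a}\.zewski \cite{Rz} recently showed that these are hard for $k\ge6$.

Much less is known for $k=4$. Huang \cite{Hua} proved hardness for $H=P_7$. Chudnovsky, Spirkl and Zhong \cite{CSZ} gave a polynomial-time algorithm for $H=P_6$, although \textsc{List $4$-Coloring} is $\NP$-complete on $P_6$-free graphs \cite{GPS}. The other known tractable cases come from list coloring algorithms \cite{CGKP,HLS}. In summary, we have the following.

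\begin{ltheorem}\label{thm:known}
\textsc{$4$-Coloring} on $H$-free graphs is polynomial-time solvable if $H$ is an induced subgraph of $P_6$, $P_5+rP_1$ or $rP_3$ for some $r$. It is $\NP$-complete if $H$ contains an induced $P_7$ or is not a linear forest.
\end{ltheorem}

To the best of our knowledge, neither a quasi-polynomial-time algorithm nor a hardness proof has appeared even for $P_4+P_2$, $P_5+P_2$ or $P_6+P_1$.

\subsection{Our results}

We decide all the remaining cases. This takes three algorithms and three hardness results.

\begin{theorem}\label{thm:alg}
Let $r\ge1$, and let $H$ be one of $rP_4$, $P_5+P_3+rP_1$ and $P_6+rP_2$. Then \textsc{$4$-Precoloring Extension} can be solved in time $n^{O_r(\log^2n)}$ on $n$-vertex $H$-free graphs.
\end{theorem}

\begin{theorem}\label{thm:hard}
Let $H$ be one of $P_6+P_3$, $P_5+P_3+P_2$ and $P_5+P_4$. Then \textsc{$4$-Coloring} is $\NP$-complete on $H$-free graphs.
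\end{theorem}

Together they give our main result.

\begin{theorem}\label{thm:main}
On $H$-free graphs, \textsc{$4$-Coloring} and \textsc{$4$-Precoloring Extension} are solvable in time $n^{O_H(\log^2 n)}$ if $H$ is an induced subgraph of $rP_4$, $P_5+P_3+rP_1$ or $P_6+rP_2$ for some $r\ge1$. Otherwise, both problems are $\NP$-complete.
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:known} and~\ref{thm:hard}, both problems are $\NP$-complete unless $H$ is a linear forest containing none of $P_7$, $P_6+P_3$, $P_5+P_3+P_2$ and $P_5+P_4$. Consider a largest component of such a forest $H$. If it has at most four vertices, then $H$ is an induced subgraph of some $rP_4$. If all other components have at most two vertices, then $H$ is an induced subgraph of some $P_6+rP_2$. In the remaining case, the two largest components are $P_5$ and $P_3$, and all others are single vertices. So Theorem~\ref{thm:alg} applies in every case.
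\end{proof}

Our starting point is a theorem of Galby, de Lima, Munaro and Nikabadi \cite{GLMN}, proved in their work on \textsc{Odd Cycle Transversal}. If $H$ has no isolated vertex, then a $kH$-free graph has an \emph{$H$-amiable family} of quasi-polynomial size: a family of vertex sets, each inducing an $H$-free graph, such that every stable set lies in one of them. They obtain it by branching on a vertex whose neighborhood meets a constant fraction of the copies of $H$. Related branching arguments appear in \cite{GL,NR,PPR}, and a polynomial reduction of this kind for list coloring with $H=P_3$ appears in \cite{HLS}.

Choosing one member of an amiable family for each color produces arbitrary lists. This loses too much for us, since the list problem is already hard on $P_6$-free graphs. We therefore change the branching so that a color leaves a list only when a neighbor receives that color.

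\paragraph{Organization of the paper.} Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:prelim} fixes terminology. Section~\ref{sec:branch} contains the branching argument. Theorem~\ref{thm:alg} is proved in Section~\ref{sec:alg} and Theorem~\ref{thm:hard} in Section~\ref{sec:hard}. Section~\ref{sec:end} lists what remains open.

\subsection{Technical overview}\label{sec:overview}

\paragraph{Branching.} If two subsets of $[4]$ intersect, then one of them has at most one element outside the other. Hence, wherever there are many edges between vertices with intersecting lists, we can branch on the color of a vertex so that all branches but one make substantial progress. We stop when no vertex constrains a constant fraction of the copies of any small configuration. Each surviving configuration then has many copies such that all edges between different copies join disjoint lists. In a $kH$-free graph, for example, the vertices on which a given color is still available then induce an $H$-free graph, just like a member of an $H$-amiable family.

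\paragraph{The three algorithms.} Each algorithm ends with \textsc{$2$-Sat}, so the difficulty lies in the vertices with three or four available colors. For $rP_4$, these can be deleted after a local consistency test. For $P_5+P_3+rP_1$, we find two complementary lists whose removal leaves a disjoint union of cliques, and these cliques interact only through two-valued choices. For $P_6+rP_2$, the difficult vertices lie in modules with restricted neighborhoods. An obstruction involving three variables then contains an induced $P_5$, and a colored neighbor extends it to a forbidden $P_6$. The idea of splitting the four colors into two pairs and choosing between the pairs by \textsc{$2$-Sat} was used for $P_6$-free graphs in \cite{CSZ}. We do not use the results of that work.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $N(S)$ and $N[S]$ are the open and closed neighborhoods of $S$. Two disjoint sets are \emph{complete} if all edges between them are present, and \emph{anticomplete} if none is. A vertex outside $S$ is \emph{mixed} on $S$ if it has a neighbor and a non-neighbor in $S$. A vertex mixed on a connected set is mixed on one of its edges. A \emph{module} is a set on which no vertex is mixed, and it is \emph{proper} if it is not the whole vertex set. We write a path as the sequence of its vertices, and a list as a string such as $12$ or $123$.

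We use the following known facts.
\begin{enumerate}[label=(F\arabic*),itemsep=0pt]
\item\label{f:sat} List coloring with lists of size at most two reduces to \textsc{$2$-Sat}. A Boolean relation closed under coordinatewise majority is defined by a $2$-CNF formula \cite{Sch}.
\item\label{f:poly} \textsc{List $4$-Coloring} is polynomial-time solvable on $P_5$-free graphs \cite{HKLSS}, and so is \textsc{List $3$-Coloring} on $(P_6+rP_3)$-free graphs for every fixed $r$ \cite{CHSZ}.
\item\label{f:mod} If a graph with at least two vertices and its complement are both connected, then the graph has an induced $P_4$ \cite{Sei}, and its maximal proper modules partition its vertex set \cite{Gal}.
\item\label{f:gy} A connected graph $F$ with nonnegative vertex weights has an induced path $Q$ such that each component of $F-N[Q]$ has at most half of the total weight \cite{CPPT,Gya}.
\end{enumerate}

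An \emph{instance} is a graph $G$ with a proper partial $4$-coloring. We assume that $G$ has no $K_5$, since otherwise we reject. The uncolored vertices are \emph{free}, and $U$ denotes their set. The \emph{list} $L(v)$ of $v\in U$ consists of the colors that appear on no neighbor of $v$. We always color a vertex whose list has size one, and we reject if a list is empty. Thus every free vertex is \emph{small}, with $|L(v)|=2$, or \emph{big}, with $|L(v)|\ge3$.

The six small lists form three \emph{classes}: $\{12,34\}$, $\{13,24\}$ and $\{14,23\}$. A small vertex \emph{lies in} the class of its list, and a big vertex lies in no class. Two free vertices have disjoint lists exactly when they carry the two different lists of one class.

An edge of $G[U]$ is \emph{active} if the lists of its ends intersect. The instance is \emph{connected} if the active edges form a connected graph on $U$. Two free vertices \emph{touch} if they are equal or joined by an active edge. A vertex touches a set or tuple if it touches one of its members. Two sets are \emph{separated} if no vertex of one touches the other.

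A \emph{subinstance} is obtained by repeatedly coloring free vertices, or deleting all free vertices outside one component of the graph of active edges. Colored vertices are never deleted. Different components of this graph can be colored independently.

\section{Building ample instances}\label{sec:branch}

A \emph{monotone family} $\mathcal C$ assigns to each instance a set of tuples of free vertices. The tuples have bounded length, the set is computable in polynomial time, and it can only shrink when we pass to a subinstance. The family is \emph{$\eps$-spread} in an instance if every free vertex touches at most $\eps|\mathcal C|$ of its tuples. In particular, an empty family is $\eps$-spread.

\begin{theorem}\label{thm:spread}
Fix $\eps\in(0,1)$ and finitely many monotone families. An $n$-vertex instance can be decided in time $n^{O(\log^2n)}$, given an oracle for its connected subinstances in which all these families are $\eps$-spread.
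\end{theorem}

\begin{proof}
Let $\ell$ bound the length of the tuples. The \emph{weight} of a tuple is the sum of the sizes of its lists. The weight of a family $\mathcal C$ is the total weight of its tuples. It lies between $2|\mathcal C|$ and $4\ell|\mathcal C|$, and it never increases.

The algorithm is recursive. It accepts if $U$ is empty, and it splits every disconnected instance into its components. It works in \emph{phases}, and a running phase continues in each component after a split. Suppose that no phase is running. If all families are $\eps$-spread, we call the oracle. Otherwise we start a phase for a family $\mathcal C$ that is not $\eps$-spread, and we let $m$ be its size at this moment.

During the phase, a free vertex is \emph{heavy} if it touches more than $\eps m/2$ of the current tuples of $\mathcal C$. The set of heavy vertices can only shrink. The phase ends when no vertex is heavy, or when the weight of $\mathcal C$ has dropped by at least $\eps m/22$.

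Suppose that a phase ends with no heavy vertex, and that $\mathcal C$ later fails again to be $\eps$-spread. Then $|\mathcal C|<m/2$, so its weight has dropped by at least $m$. Hence the weight of a family drops by a constant fraction between the starts of any two of its phases. Each branch of the recursion therefore has $O(\log n)$ phases.

We now describe a step of a phase. There are eleven possible lists. So for each heavy vertex $h$ there is a list $B$ such that, in at least $\eps m/22$ tuples, $h$ touches a vertex with list $B$. Choose a set $S$ containing at least a $1/121$ fraction of the heavy vertices, all with the same list $A$ and the same choice of $B$. Since $A$ and $B$ are intersecting subsets of $[4]$, we have $|A\setminus B|\le1$ or $|B\setminus A|\le1$.
\begin{itemize}
\item If $|A\setminus B|\le1$, we branch on the color of one vertex of $S$. A color in $A\cap B$ lowers the weight of $\mathcal C$ by at least $\eps m/22$, which ends the phase.
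\item Otherwise $A\ne B$ and $|B\setminus A|\le 1$. By averaging, some vertex $u$ with list $B$ has at least $\eps|S|/(22\ell)$ neighbors in $S$. We branch on the color of $u$. A color in $A\cap B$ lowers the total list size of the heavy vertices by a constant fraction. This can happen $O(\log n)$ times in a phase.
\end{itemize}
Call a choice of a color in $A\cap B$ \emph{fast}. Each step has at most one choice that is not fast. A branch has at most $n$ steps, of which $O(\log^2n)$ make fast choices. An internal node of the recursion is determined by its depth, the positions and colors of the preceding fast choices, and one of its free vertices. This vertex identifies the component followed at each split. Thus there are $n^{O(\log^2n)}$ nodes, and each takes polynomial time.
\end{proof}

Fix $r\ge1$. A \emph{copy} of a set $P\subseteq U$ is a set $P'\subseteq U$ with an isomorphism $v\mapsto v'$ from $G[P]$ to $G[P']$ such that $L(v)\subseteq L(v')$ for all $v\in P$. An instance is \emph{ample} if it is connected and, for all $P,S\subseteq U$ with $|P|\le16$ and $|S|\le100r$, some copy of $P$ is separated from $S$.

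\begin{corollary}\label{cor:ample}
In Theorem~\ref{thm:spread}, we may also require that the oracle is called only on ample instances.
\end{corollary}

\begin{proof}
For every graph $J$ on $[p]$ with $p\le16$, and all lists $T_1,\dots,T_p$, add the family of tuples $(v_1,\dots,v_p)$ of distinct free vertices that induce $J$ in this order and satisfy $T_i\subseteq L(v_i)$. These families are monotone. Decrease $\eps$ below $1/(100r)$. Each set $P$ belongs to the family defined by its own graph and lists, and $100r$ vertices cannot touch all the tuples of that family.
\end{proof}

\section{The proof of Theorem~\ref{thm:alg}}\label{sec:alg}

For each of the three graphs $H$, we implement the oracle of Corollary~\ref{cor:ample} in polynomial time. By \ref{f:sat}, we may always assume that there is a big vertex.

\subsection{Excluding $rP_4$}

An ample $rP_4$-free instance has the following property:
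\begin{equation}\label{eq:p4}
\text{no induced $P_4$ of $G[U]$ has pairwise intersecting lists.}
\end{equation}
Indeed, $r$ pairwise separated copies of such a path would be pairwise anticomplete.

In this subsection we discard the colored vertices and regard $G=G[U]$ as a list coloring instance. Property \eqref{eq:p4} is preserved by deleting vertices and shrinking lists.

\begin{lemma}\label{lem:delete}
Assume \eqref{eq:p4}, and let $D$ be a component of the subgraph induced by the big vertices. Suppose that, for every vertex $u$ and every $c\in L(u)$, some coloring of $G[N[D]\cup\{u\}]$ gives $u$ the color $c$. If $G-D$ is colorable, then so is $G$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a coloring of $G-D$. For a color $c$, let $O_c$ be the set of vertices outside $N[D]$ with $\varphi$-color $c$, and let
\[
S_c=\{u\in N(D): c\in L(u)\text{ and $u$ has a neighbor in }O_c\}.
\]
A coloring of $N[D]$ \emph{respects} $c$ if it does not use $c$ on $S_c$. It suffices to find one that respects all four colors. We begin with three observations.
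\begin{enumerate}[(a)]
\item \emph{$S_c$ is complete to $D$.} Otherwise some $u\in S_c$ is mixed on an edge $vv'$ of $D$. With a neighbor $w\in O_c$ of $u$, we get a path $wuvv'$ violating \eqref{eq:p4}.
\item \emph{A coloring of $N[D]$ that does not respect $c$ uses $c$ only on $S_c$.} Let $u\in S_c$ have color $c$, and let $w\in O_c$ be adjacent to $u$. By (a), no vertex of $D$ has color $c$. Let $t\in N(D)\setminus S_c$ have $c$ in its list, and let $v\in D$ be adjacent to $t$. Then $t$ is adjacent to $u$, since otherwise $wuvt$ violates \eqref{eq:p4}.
\item \emph{Each color $c$ is respected by some coloring of $N[D]$.} The sets $N(w)\cap S_c$ with $w\in O_c$ form a chain under inclusion. Indeed, suppose that $u\in S_c$ is adjacent to $w$ but not $w'$, and $u'\in S_c$ is adjacent to $w'$ but not $w$. As $O_c$ is stable, one of $wuu'w'$ and $wuvu'$, with $v\in D$, violates \eqref{eq:p4}. So $S_c$ is empty or some $w\in O_c$ is complete to it, and the hypothesis of the lemma gives the coloring.
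\end{enumerate}

Suppose that some set $C$ of colors cannot be respected simultaneously, and take $C$ minimal. Then $|C|\ge2$, and $S_c\neq\emptyset$ for all $c\in C$. Fix distinct $i,j\in C$. Let $\beta$ respect $C\setminus\{j\}$, and let $\gamma$ respect $C\setminus\{i\}$. By (b), $\beta$ uses $j$ only on $S_j$, and $\gamma$ uses $i$ only on $S_i$.

The vertices of $N(D)$ are small, so we can define $\mu$ on $N(D)$ as the majority of $\beta$, $\gamma$ and $\varphi$. This is a proper coloring, and it respects $C$. If $\mu(t)=i$, then $t\notin S_i$, so $\gamma(t)\ne i$ and hence $\beta(t)=i$. Similarly, $\mu(t)=j$ implies $\gamma(t)=j$.

Extend $\mu$ to $v\in D$ by the first applicable rule: use $i$ if $\beta(v)=i$; use $j$ if $\gamma(v)=j$; use $\beta(v)$ if $\beta(v)=\gamma(v)$. The result is proper. Indeed, its color class $i$ lies in that of $\beta$, its color class $j$ lies in that of $\gamma$, and any other color is given only to vertices that have it in two of $\beta,\gamma,\varphi$. It remains to choose $\beta$ and $\gamma$ so that some rule applies to every $v\in D$, which contradicts the choice of $C$. If no rule applies to $v$, then $\{\beta(v),\gamma(v)\}=[4]\setminus\{i,j\}$.

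Suppose first that $C$ has a third color $k$. A vertex $u\in S_k$ has the same color $d$ under $\beta$ and $\gamma$. If $d=i$, then $u\in S_i$ because of $\gamma$, although $\beta$ respects $i$. So $d\ne i$, and likewise $d\ne j$. By (a), neither $\beta$ nor $\gamma$ uses $d$ on $D$, so a rule always applies.

Now let $C=\{i,j\}$. By (a), every coloring of $N[D]$ that uses $i$ on $D$ can serve as $\beta$, and every one that uses $j$ on $D$ can serve as $\gamma$. Each $v\in D$ has $i$ or $j$ in its list. So, by the hypothesis, $v$ has color $i$ in some $\beta$ or color $j$ in some $\gamma$. This settles the case $|D|=1$.

Let $|D|\ge2$ and $u\in S_i$. If $\beta(u)=j$, then $u\in S_i\cap S_j$ and $L(u)=\{i,j\}$, which leaves no color for $\varphi(u)$. Thus every $\beta$ avoids on $D$ both $j$ and a color outside $\{i,j\}$. Hence $G[D]$ is bipartite, and every $\beta$ gives color $i$ to one whole side. Likewise, every $\gamma$ gives color $j$ to one whole side. Each side is colored in one of these two ways by some $\beta$ or $\gamma$. We can therefore choose $\beta$ and $\gamma$ so that they cover different sides.
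\end{proof}

The algorithm picks a component $D$ and tests the hypothesis of Lemma~\ref{lem:delete}. If it fails for a pair $(u,c)$, we delete $c$ from $L(u)$. Otherwise we delete $D$. We repeat this until no big vertex is left.

The tests are made by recursion on the number $q\le4$ of colors that occur in big lists. After $u$ is colored, all big vertices of the test instance lie in $D$. If $|D|=1$, we try each color for its vertex. Otherwise $G[D]$ is connected and $P_4$-free, so by \ref{f:mod} it splits into two nonempty sets complete to each other. We try every division of the $q$ colors into two nonempty sets, one for each part. At most one part then contains big vertices, so $q$ decreases. The recursion has depth at most two, and the running time is polynomial.

\subsection{Excluding $P_5+P_3+rP_1$}

Consider an ample $(P_5+P_3+rP_1)$-free instance. By \ref{f:poly}, we may assume that $G[U]$ has an induced $P_5$. Moreover, $G[U]$ is $(P_5+P_3)$-free, since otherwise we could add $r$ separated copies of a big vertex.

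\begin{lemma}\label{lem:cluster}
There is a class $\pi$ such that the free vertices outside $\pi$ induce a $P_3$-free graph.
\end{lemma}

\begin{proof}
Call an induced $P_5$ \emph{pure} if all its small vertices lie in one class $\pi$. Such a path proves the lemma: an induced $P_3$ outside $\pi$ would be anticomplete to a separated copy of it. So assume that there is no pure path.

Let $Q$ be an induced $P_5$ in $G[U]$. There are two nonadjacent big vertices. Let $v,s,t$ be the first three vertices of a shortest path of active edges between them. They induce a $P_3$ with pairwise intersecting lists. Take $26$ copies $v_is_it_i$ of it, separated from each other and from $Q$. They are pairwise anticomplete. Each has an edge to $Q$, and this edge is not active, so it does not contain $v_i$.

If $s_i$ and $s_j$ have a common neighbor $h$ in $Q$, then $v_is_ihs_jv_j$ is pure. So at most five of the $s_i$ have neighbors in $Q$. Among the other copies, there are five whose vertices $t_i$ have a common neighbor $h\in Q$. These five copies and $h$ induce a tree on $16$ vertices. Let $\pi$ be the class of $h$, which also contains these $t_i$.

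Suppose that $R$ is an induced $P_3$ outside $\pi$. Replace the tree by a copy separated from $R$, keeping the notation. Only the vertices $s_i$ can have neighbors in $R$. No path $s_it_iht_js_j$ is anticomplete to $R$, so at least four of the $s_i$ do. Two of them have a common neighbor $g\in R$, and then $v_is_igs_jv_j$ is pure, a contradiction.
\end{proof}

We may assume that $\pi=\{12,34\}$. Let $X$ and $Y$ be the sets of vertices with lists $12$ and $34$, and let $W=U\setminus(X\cup Y)$. The components of $G[W]$ are cliques of size at most four, which we call \emph{cells}. Every edge of $G[X\cup W]$ that is not active lies in a cell. The graph $G[X\cup W]$ has two further properties.
\begin{enumerate}[label=(Z\arabic*)]
\item\label{z:p5} It is $P_5$-free.
\item\label{z:list} If $uabd$ is an induced path and a color $c\in\{1,2\}$ belongs to the lists of $a$, $b$ and $d$, then $c\in L(u)$.
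\end{enumerate}
For \ref{z:p5}, take an induced $P_5$ and a copy of its first three vertices, separated from the path and from the cells that it meets. Together they induce $P_5+P_3$. For \ref{z:list}, suppose that $c\notin L(u)$. Then $u\in W$, and $u$ has a neighbor $p$ colored $c$. The path $puabd$ is induced. Take $r+1$ copies of $abd$, separated from each other, from $\{a,b,d\}$ and from the cell of $u$. With $puabd$ they induce $P_5+(r+1)P_3$, a contradiction.

We have to choose the set $A\subseteq W$ of vertices that get a color in $\{1,2\}$. The instance is colorable exactly when, for some $A$, the graph $G[X\cup A]$ has a list coloring with colors $1,2$ and $G[Y\cup(W\setminus A)]$ has one with colors $3,4$. We analyze the first condition; the second is symmetric.

We reject if $G[X]$ is not bipartite. A vertex of $W$ adjacent to both ends of an edge of $G[X]$ cannot be in $A$. We record this and remove the vertex from $G[X\cup W]$. Next, while the neighborhood of some $x\in X$ is contained in that of another $x'\in X$, we remove $x$, since it can copy the color of $x'$. Let $G_X$ be the resulting graph. It satisfies \ref{z:p5}, \ref{z:list} and the following.
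\begin{enumerate}[label=(Z\arabic*),start=3]
\item\label{z:tri} No triangle has two vertices in $X$.
\item\label{z:dom} Distinct vertices of $X$ have incomparable neighborhoods.
\end{enumerate}

Let $Z$ be a component of $G_X$. A set $A\subseteq W\cap Z$ is \emph{admissible} if $(X\cap Z)\cup A$ has a list coloring with colors $1,2$. A \emph{box} is a family of sets $A$ defined by a separate condition on $A\cap K$ for each cell $K$.

\begin{lemma}\label{lem:boxes}
If $Z$ meets at least three cells, then its admissible sets form a union of two boxes, which can be computed in polynomial time.
\end{lemma}

\begin{proof}
Restrict $X$, $W$ and the cells to $Z$. A component of $Z[X]$ is \emph{shared} if it has neighbors in at least two cells. Once the shared components are colored, the sets $A$ to which this coloring extends form a box. So we are done if there is only one shared component. Assume that there are at least two.

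Let $Z^-$ be the connected graph obtained from $Z$ by deleting the components of $Z[X]$ that are not shared. The \emph{trace} of $w\in W$ is $L(w)\cap\{1,2\}$. We claim that one of the following holds in $Z^-$.
\begin{enumerate}[(i)]
\item For some cell $K$, the set $R=W\setminus K$ is complete to $E=N(R)$.
\item There are exactly two shared components, one of them is a single vertex $x$, and all vertices of $W$ have the same trace.
\end{enumerate}

\emph{Case 1: every shared component is a single vertex.} If two such vertices have neighbors in a common cell, then the sets of cells in which they have neighbors are nested, by \ref{z:p5}. Since $Z^-$ is connected, some $x\in X$ has neighbors in all cells. By \ref{z:p5}, it is mixed on at most one cell.

Let $x'$ be any other shared vertex. By \ref{z:dom}, it has a neighbor $b$ nonadjacent to $x$. So the cell $K$ of $b$ is the unique cell on which $x$ is mixed, and $x$ is complete to $R=W\setminus K$. The vertex $x'$ has a neighbor $w\in R$. For every $w'\in R$ outside the cell of $w$, the path $w'xwx'b$ is not induced, so $x'$ is adjacent to $w'$. Such a $w'$ exists, and repeating the argument with $w'$ shows that $x'$ is complete to $R$. Thus (i) holds.

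\emph{Case 2: some shared component $F$ has an edge.} By connectivity, some $x\in X\setminus F$ has a neighbor $w'$ in a cell that contains a neighbor $w$ of some $f\in F$. Let $f'$ be a neighbor of $f$ in $F$. Then $x$ has a common neighbor with $f$ or $f'$, since otherwise $f'fww'x$ is an induced path. So we may assume that $f'fwx$ is an induced path.

A neighbor of $x$ in $X$ would extend this path, by \ref{z:tri}. Hence $\{x\}$ is a component of $Z[X]$. This holds for every vertex $x$ chosen as above. By \ref{z:p5}, every neighbor of $x$ outside the cell of $w$ is adjacent to $f$ or $f'$. Such a neighbor exists, and using it in place of $w$ gives $N(x)\subseteq N(f)\cup N(f')$.

Let $W_1=N(x)\cap N(f)$ and $W_2=N(x)\cap N(f')$. These sets are disjoint by \ref{z:tri} and nonempty by \ref{z:dom}. Their union meets at least two cells. So there are $w_1\in W_1$ and $w_2\in W_2$ in different cells, and $C=xw_1ff'w_2$ is an induced cycle. We show that, for any such pair,
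\begin{equation}\label{eq:clone}
\text{every $u\in W$ outside the cells of $w_1$ and $w_2$ belongs to $W_1\cup W_2$.}
\end{equation}
No vertex has exactly one neighbor on $C$, by \ref{z:p5}. With \ref{z:tri}, this proves \eqref{eq:clone} when $u$ has a neighbor on $C$. Otherwise take a shortest path from $u$ to $C$, and let $t,y$ be its last two vertices outside $C$. If the neighbors of $y$ on $C$ form a stable set, then $t$, $y$ and three vertices of $C$ induce a $P_5$. So $y$ forms a triangle with an edge of $C$, and by \ref{z:tri} it lies in the cell of $w_1$ or $w_2$. Then $t\in X$, so $t$ has a predecessor $t'$ on the path. The vertex $y$ is mixed on an edge of $C$, and this edge forms an induced $P_5$ with $t'ty$. This proves \eqref{eq:clone}.

By symmetry, a third cell contains a vertex $w_3\in W_1$. Let $K$ be the cell of $w_2$, and let $R=W\setminus K$. Applying \eqref{eq:clone} to $(w_1,w_2)$ and $(w_3,w_2)$ gives $R\subseteq W_1\cup W_2$.

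Suppose that $R\subseteq W_1$. Let $y\in X\setminus\{x,f\}$ have a neighbor $u\in R$. On the cycle $xuff'w_2$, the vertex $y$ has exactly one more neighbor, which is $f'$ or $w_2$. For $u'\in R$, the path $yf'w_2xu'$ or $yw_2f'fu'$, respectively, is not induced. So $y$ is complete to $R$, and (i) holds.

Suppose instead that $R$ contains some $w_4\in W_2$. One of $w_1,w_3$ lies outside the cell of $w_4$, so \eqref{eq:clone} gives $W=W_1\cup W_2$. Now $F$ has neighbors in every cell, so all other shared components are single vertices. Since $x$ is complete to $W$, \ref{z:dom} shows that $\{x\}$ is the only one. Nonadjacent vertices $u_1\in W_1$ and $u_2\in W_2$ have the same trace, by \ref{z:list} applied to $u_1xu_2f'$ and $u_2xu_1f$. Hence $w_1,w_2,w_3$ have the same trace. Each vertex of $W_2$ is nonadjacent to $w_1$ or $w_3$, and each vertex of $W_1$ is nonadjacent to $w_2$ or $w_4$. So (ii) holds, and the claim is proved.

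\emph{The two boxes.} In case (ii), we may fix the color of $x$. If the common trace has one color, we give $x$ the other. If it has two, the colors $1$ and $2$ can be exchanged throughout $Z$. The two colorings of the other shared component then give the two boxes.

In case (i), the set $E$ is stable by \ref{z:tri}, and it meets every shared component. Take distinct $x,x'\in E$. By \ref{z:dom}, there are $a\in N(x)\setminus N(x')$ and $b\in N(x')\setminus N(x)$. They lie outside $R\cup E$, so they are anticomplete to $R$. For $w\in R$, the path $axwx'b$ is not induced, so $a$ is adjacent to $b$. Applying \ref{z:list} to $axwx'$ and $bx'wx$ shows that $L(a)$ and $L(b)$ contain the trace of $w$. Applying it to $w'xab$ shows that so does $L(w')$, for every $w'\in R$. Hence all vertices of $R$ have the same trace.

The admissible sets disjoint from $R$ form one box. For any other admissible set, all of $E$ gets one color $d$, and the other color of $\{1,2\}$ belongs to the common trace. For a fixed such $d$, the sets that can be colored in this way form a box, because no component of $Z-E$ meets two cells. If both values of $d$ are possible, then the trace is $\{1,2\}$. The conditions on the cells in $R$ then do not depend on $d$, so the two values together still give one box.

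Conditions (i) and (ii) can be tested directly, and the condition on each cell is computed by \ref{f:sat}.
\end{proof}

Define $G_Y$ symmetrically. Introduce a Boolean variable for each component of $G_X$ or $G_Y$ that meets at least three cells; it selects one of the two boxes. Link two cells if they are the only cells met by some component. Each cell meets at most one component of $G_X$ and at most one of $G_Y$. So the links arrange the cells into paths and cycles, and each of these involves at most two variables.

A cell has at most $16$ subsets. Thus, for each path or cycle, dynamic programming finds the values of its variables for which $A$ can be chosen on its cells. This is a \textsc{$2$-Sat} instance equivalent to the coloring instance.

\subsection{Excluding $P_6+rP_2$}

Let $\delta=10^{-5}/r$. We start with a lemma that does not involve colors.

\begin{lemma}\label{lem:hub}
Let $F$ be a connected graph with no $K_5$ and no induced $P_6+rP_2$. Let $\nu$ be a probability distribution on edges of $F$, none of which is contained in a proper module. Then, for some vertex $h$, the edges meeting $N[h]$ have measure at least $\delta$.
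\end{lemma}

\begin{proof}
Suppose not. Then $F$ is $P_6$-free, since we could greedily add $r$ anticomplete edges to an induced $P_6$.

Assign the measure of each edge to one of its ends. Apply \ref{f:gy} in six rounds, each time to all remaining components of weight more than $1/64$. This uses at most $384$ paths with at most five vertices each. Since $F$ has diameter at most four, their union lies in a connected set $\Gamma_0$ with $|\Gamma_0|\le10^4$. The edges inside any one component of $F-N[\Gamma_0]$ have measure at most $1/64$. Let $\mathcal E_0$ be the set of edges in the support of $\nu$ that avoid $N[\Gamma_0]$. Then $\nu(\mathcal E_0)\ge0.9$.

For $j=0,1,2$, we proceed as follows. Let $K$ be a component of $F-N[\Gamma_j]$ containing an edge of $\mathcal E_j$. It is not a module, so some $s_K\in N(\Gamma_j)$ is mixed on an edge of $K$. For two such components $K$ and $K'$, either $s_K$ has a neighbor in $K'$ or $s_{K'}$ has a neighbor in $K$. Otherwise the two edges, together with a shortest path from $s_K$ to $s_{K'}$ with interior in $\Gamma_j$, form an induced path on at least six vertices.

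By averaging, some $s=s_K$ has neighbors in components that carry at least half the measure of $\mathcal E_j$. Put $\Gamma_{j+1}=\Gamma_j\cup\{s\}$. Let $\mathcal E_{j+1}$ consist of the edges of $\mathcal E_j$ that lie in these components, lie outside $K$, and avoid $N[s]$. Then
\[
\nu(\mathcal E_{j+1})\ge\nu(\mathcal E_j)/2-1/64-\delta .
\]
Let $e\in\mathcal E_{j+1}$. Let $K'$ be its component in $F-N[\Gamma_j]$, and let $K''$ be its component in $F-N[\Gamma_{j+1}]$. Some vertex $a_j\in K'\cap N(s)$ has a neighbor in $K''$. If $a_j$ were mixed on an edge of $K''$, then this edge, $a_j$, $s$ and the edge of $K$ on which $s$ is mixed would induce a $P_6$. So $a_j$ is complete to $K''$.

The displayed inequality gives $\nu(\mathcal E_3)>0$. An edge of $\mathcal E_3$ and its vertices $a_0,a_1,a_2$ form a $K_5$, a contradiction.
\end{proof}

A pair $(v,s)$ of adjacent free vertices is \emph{exposed} if $v$ is big and no module of $G[U]$ containing $v$ and $s$ has a common neighbor in $G$. This can be tested on the smallest module containing them. We use two families.
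\begin{itemize}
\item $\mathcal C_1$ consists of the exposed pairs $(v,s)$ in which $s$ is big.
\item $\mathcal C_2$ consists of the tuples $(v,s,a,b)$ of free vertices, possibly with $v=a$, such that $(v,s)$ is exposed, $sab$ is an induced path, and two further conditions hold. First, if $s$ is small, then $a$ and $b$ lie outside its class. Second, $ab$ is active or $v$ has no neighbor in $\{a,b\}$.
\end{itemize}
Both families are monotone. Indeed, a module restricts to a module, and a neighbor of $v$ is not deleted while $v$ is present and big. The conditions on the lists remain true when the lists are enlarged.

Apply Corollary~\ref{cor:ample} with these families and $\eps=11^{-4}\delta/(4r+6)$. Consider an ample $(P_6+rP_2)$-free instance in which both are $\eps$-spread. Since $G[U]$ is connected, each of its nonempty proper modules has a common neighbor. So no exposed pair lies in a proper module, and Lemma~\ref{lem:hub} applies to exposed pairs.

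\begin{lemma}\label{lem:empty}
The families $\mathcal C_1$ and $\mathcal C_2$ are empty.
\end{lemma}

\begin{proof}
Every edge at a big vertex is active. If $\mathcal C_1\neq\emptyset$, then Lemma~\ref{lem:hub} gives a vertex touching a $\delta$ fraction of $\mathcal C_1$, a contradiction.

Suppose that $\mathcal C_2\neq\emptyset$. Keep at least an $11^{-4}$ fraction of its tuples, all with the same four lists. Lemma~\ref{lem:hub} gives a free vertex $h$ such that $N[h]$ meets $\{v,s\}$ in a $\delta$ fraction of these. By the choice of $\eps$, we can pick $r+2$ such tuples $(v_i,s_i,a_i,b_i)$ that are separated from each other and from $h$.

Then $h$ is adjacent to every $s_i$, and their lists are complementary. Hence $h$ is nonadjacent to all $v_i$, $a_i$ and $b_i$. Every edge between two different tuples has the form $a_ib_j$. If there is no such edge, then the path $b_1a_1s_1hs_2a_2$ and the edges $a_ib_i$ with $i\ge3$ induce $P_6+rP_2$.

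So we may assume that $a_1$ is adjacent to $b_2$. Then the edges $a_ib_i$ are not active, so $v_1$ has no neighbor in $\{a_1,b_1\}$. Now the path $v_1s_1a_1b_2a_2s_2$ and the edges $v_is_i$ with $i\ge3$ induce $P_6+rP_2$.
\end{proof}

If $U$ has a common neighbor, then only three colors occur in the lists, and \ref{f:poly} applies. If $U$ splits into two nonempty sets complete to each other, we try all divisions of the colors between them and again use \ref{f:poly}. So assume that neither holds. By \ref{f:mod}, the maximal proper modules of $G[U]$ partition $U$.

A \emph{pod} is a connected component of a maximal proper module, provided that this component contains a big vertex. A pod is itself a module. Its \emph{ports} are its neighbors in $U$. Each port forms an exposed pair with each big vertex of the pod. Hence Lemma~\ref{lem:empty} gives the first two of the following properties.
\begin{enumerate}[label=(P\arabic*)]
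\item\label{p:small} Ports are small. Consequently, distinct pods are anticomplete, and no port belongs to a pod.
\item\label{p:mixed} Let $s$ be a port of a pod $K$, and let $ab$ be an edge of $G[U]$ with both ends outside the class of $s$. If $ab$ is active or anticomplete to $K$, then $s$ is not mixed on $ab$. In particular, ports of $K$ in different classes are adjacent.
\item\label{p:path} Let $T$ be a small list, and suppose that some edge of $G[U]$ has $T$ contained in both its lists. Then there is no induced $P_6$ in which every vertex is either free with a list meeting $T$, or colored with a color of $T$.
\end{enumerate}
For \ref{p:path}, take $r$ copies of the edge, separated from each other and from the free vertices of the path. They would be anticomplete to each other and to the path.

A pod is a \emph{$j$-pod} if its ports lie in exactly $j$ classes. We treat the three values of $j$ in turn.

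\paragraph{$3$-pods.} Let $s_1,s_2,s_3$ be ports of one pod that lie in different classes. They form a triangle. We claim that every free vertex is adjacent to each $s_i$ whose class does not contain it. This holds in the pod. Suppose that it holds for $w$, and let $ww'$ be an active edge. The class of some $s_i$ contains neither $w$ nor $w'$, so $s_i$ is adjacent to $w'$ by \ref{p:mixed}. Applying \ref{p:mixed} to the edge $s_iw'$ gives the claim for $w'$. The claim follows since the instance is connected.

Thus all big vertices are complete to the triangle. We try its colorings and apply \ref{f:sat}. From now on, assume that there is no $3$-pod.

\paragraph{$2$-pods.} For a $2$-pod $K$, we express by $2$-clauses the condition that a proper coloring of its ports extends to $K$. By symmetry, the lists of the ports are among $12,34,13,24$.

Suppose that some coloring of $K$ and its ports gives different colors to two ports with the same list. By symmetry, this list is $12$, and a port of the other class has list $13$ and color $3$. Then $K$ is a single vertex with color $4$, and no port can have list $24$ or $34$. So color $4$ is always available for $K$, and no clause is needed.

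Otherwise we require that ports with equal lists have equal colors, and we keep one representative for each list. With two representatives, any condition is a $2$-CNF formula. With three, say with lists $12,13,34$, the possible colorings are
\[
(1,3,4),\quad(2,3,4),\quad(2,1,4),\quad(2,1,3).
\]
Each coordinate changes only once along this sequence, so every subset of it is closed under majority. With four representatives, there are only two possible colorings. Hence \ref{f:sat} gives the clauses. Every test made here uses at most three colors on $K$, so \ref{f:poly} applies.

\paragraph{$1$-pods.} Let the ports of $K$ lie in the class $\{T,T'\}$. An \emph{option} for $K$ assigns $T$ or $T'$ to each vertex of $K$, as the set from which its color must come. Two options suffice.

If both lists occur on ports, then $K$ uses at most one color from each of $T$ and $T'$. Since $K$ is connected, there are at most two ways to divide it into two such stable sets. Suppose that only $T$ occurs. If $K$ can be colored from $T'$, then the constant option $T'$ suffices. Otherwise every solution uses exactly one color $c\in T$ on $K$, and all ports have the other color of $T$. For each $c\in T$, we find one coloring of $K$ from $T'\cup\{c\}$, if there is one, and take the option that it defines.

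\paragraph{The formula.} For a small list $T$, consider the subgraph induced by the vertices with list $T$ outside the pods. Let $F_T$ be the union of its components that contain a port of a $1$-pod.

A port $t$ outside the class of $T$ has no neighbor in $F_T$. Otherwise, applying \ref{p:mixed} along a path in $F_T$ shows that $t$ is adjacent to a big vertex of a $1$-pod whose ports lie in the class of $T$. This is impossible. In particular, no vertex of $F_T$ is a port of a $2$-pod.

Next, $F_T$ is anticomplete to $F_{T'}$ whenever $T$ and $T'$ are in different classes. Otherwise there are big vertices $v$ and $v'$, in $1$-pods of these two classes, joined by a path with interior in $F_T\cup F_{T'}$. Take a shortest one. By the previous paragraph, the two vertices after $v$ are in $F_T$, and the two before $v'$ are in $F_{T'}$. This contradicts \ref{p:path}.

Call a free vertex \emph{explicit} if it lies in no pod and in no $F_T$. We use one Boolean variable for the color of each explicit vertex, and one for the option of each $1$-pod. We reject if a $1$-pod has no option. Given values of the variables, let $\Omega_T$ consist of
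\begin{itemize}[itemsep=0pt]
\item the vertices of $F_T$;
\item the vertices of $1$-pods to which the chosen option assigns $T$; and
\item the explicit vertices outside the class of $T$ whose color belongs to $T$.
\end{itemize}
Give each $u\in\Omega_T$ the list $L(u)\cap T$. By the last two paragraphs, the instance is colorable exactly when some assignment colors the explicit vertices properly, satisfies the clauses of the $2$-pods, and makes every $G[\Omega_T]$ colorable. The next lemma shows that the last condition also consists of $2$-clauses.

\begin{lemma}\label{lem:binary}
A minimal uncolorable set $M\subseteq\Omega_T$ contains vertices of at most two variables.
\end{lemma}

\begin{proof}
Suppose that $M$ contains vertices of three variables. By minimality, no list in $M$ is empty. Call $u\in M$ \emph{rigid} if $|L(u)\cap T|=1$. Explicit vertices in $M$ are rigid. Vertices of different variables are nonadjacent unless both are explicit.

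Suppose that $G[M]$ is bipartite. By minimality, it is a path whose only rigid vertices are its ends. It has three pairwise nonadjacent vertices, so it has at least five vertices. By \ref{p:path}, it has exactly five. Since it is uncolorable, its ends are forced to different colors. Let $c$ be the color of $T$ missing from the list of one end. That end has a neighbor $p$ colored $c$. The other four vertices have $c$ in their lists, so they are nonadjacent to $p$. Then $M\cup\{p\}$ contradicts \ref{p:path}.

So $G[M]$ is an odd cycle. If it has at least two rigid vertices, then some arc between consecutive rigid vertices is uncolorable, and this arc contains all of $M$. Hence there are at most two rigid vertices, and if there are two, they are adjacent. The cycle is therefore not a triangle, and by \ref{p:path} it has length five.

Two of our three vertices are now adjacent, so they are explicit; call them $a$ and $b$. The third vertex $k$ lies in a $1$-pod $K$, which is anticomplete to $\{a,b\}$. The common neighbor of $k$ and $a$ on the cycle is a port of $K$ that is mixed on $ab$. This contradicts \ref{p:mixed}.
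\end{proof}

For each $T$ and each choice of values for at most two variables, we test by \ref{f:sat} whether $F_T$ and the vertices that these values put in $\Omega_T$ can be colored. If not, we add the clause forbidding this choice. By Lemma~\ref{lem:binary}, the resulting \textsc{$2$-Sat} formula is equivalent to the instance. This completes the proof of Theorem~\ref{thm:alg}.

\section{The proof of Theorem~\ref{thm:hard}}\label{sec:hard}

We reduce from \textsc{$3$-Sat}. As in earlier reductions \cite{CGKP,GPS,HLS,Hua}, we destroy long induced paths by adding edges between vertices that cannot share a color.

For each variable, take two adjacent \emph{literal vertices} with list $12$. A literal is true when its vertex has color $1$. For each clause $\ell_1\vee\ell_2\vee\ell_3$, take a \emph{clause vertex} $v$ with list $123$. Join it to its literals by three paths, whose new interior vertices have the following lists:
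\begin{align*}
\text{path }1:&\quad v-13-34-42-\ell_1,\\
\text{path }2:&\quad v-21-13-34-42-\ell_2,\\
\text{path }3:&\quad v-34-42-\ell_3.
\end{align*}
Add vertices $z_1,\dots,z_4$ with $L(z_c)=\{c\}$. Finally, join every two vertices with disjoint lists, and call the resulting graph $G_1$. The graph $G_2$ is built in the same way, except that path $1$ is replaced by
\[
v-12-24-43-31-\neg\ell_1 .
\]

\begin{lemma}
Each of $G_1$ and $G_2$ is $4$-colorable if and only if the formula is satisfiable.
\end{lemma}

\begin{proof}
The vertices $z_c$ form a clique, so we may assume that $z_c$ has color $c$. The $4$-colorings are then the list colorings. If a clause vertex has color $c$, then each interior vertex of path $c$ must take the second digit of its list, as written above. This forces $\ell_c$ to be true.

Conversely, given a satisfying assignment, choose a true literal $\ell_c$ in each clause and give the clause vertex color $c$. Use the second digits on path $c$ and the first digits on the other two paths. This is a list coloring.
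\end{proof}

For $c\in[4]$, let $Q_c$ consist of the clause vertices and the vertices whose list has size two and contains $c$. Exactly two of the lists $12,13,24,34$ occur in $Q_c$. The following facts can be read off the construction.
\begin{enumerate}[(a)]
\item Each component of $Q_c$ is a path on at most four vertices, or a pair of literal vertices with pendant neighbors. So $Q_c$ is $P_5$-free.
\item Every component of $Q_4$ with more than two vertices is a $P_3$ containing a clause vertex.
\item The clause vertices and the vertices with one fixed list of size two induce components with at most two vertices in $G_1$, and at most three in $G_2$.
\end{enumerate}

\begin{lemma}\label{lem:pairs}
Let $P$ be an induced $P_3$ in $G_1$ or an induced $P_4$ in $G_2$. Let $P'$ be an induced path with at least five vertices that is anticomplete to $P$. Then one of the two paths contains both lists $12$ and $34$, and the other contains both lists $13$ and $24$. The only other list that can occur on either path is $123$.
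\end{lemma}

\begin{proof}
If $z_c\in P$, then $P'\subseteq Q_c$, contrary to (a). Suppose that $P$ does not contain both lists of a class. Then $P$ lies in some $Q_c$, and by (c) it contains both small lists of $Q_c$. So $P'\subseteq Q_c\cup\{z_c\}$. If $c\neq4$, then $z_c$ has no neighbor in $Q_c$. If $c=4$, then $z_c$ has a neighbor in $P$, by (b). In both cases $P'\subseteq Q_c$, contrary to (a).

So $P$ contains both lists of a class. Then $P'$ consists of clause vertices and vertices of the other class, and by (c) it contains both lists of that class. This in turn restricts $P$ as claimed.
\end{proof}

Only clause vertices can be anticomplete to both paths of Lemma~\ref{lem:pairs}, and they form a stable set. Hence $G_1$ is $(P_5+P_3+P_2)$-free.

In $G_1$, the vertices of each class induce a $P_4$-free graph, and the neighbors of a clause vertex in one class form a clique. So clause vertices can only be ends of $P'$, and $P'$ has at most five vertices. Hence $G_1$ is $(P_6+P_3)$-free.

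In $G_2$, the class $\{13,24\}$ induces a complete bipartite graph that is anticomplete to the clause vertices. So neither $P$ nor $P'$ can be the path that contains the lists $13$ and $24$. Hence $G_2$ is $(P_5+P_4)$-free. This completes the proof of Theorem~\ref{thm:hard}.

\section{Concluding remarks}\label{sec:end}

We have shown that, for every graph $H$, \textsc{$4$-Coloring} on $H$-free graphs is either solvable in quasi-polynomial time or $\NP$-complete, and we have determined which case holds. None of the cases of Theorem~\ref{thm:alg} is $\NP$-hard unless all of $\NP$ can be solved in quasi-polynomial time.

Our results do not show that these cases are solvable in polynomial time. The only superpolynomial step is the branching of Theorem~\ref{thm:spread}, since every instance that it produces is solved in polynomial time. A polynomial replacement for this step on the three classes of Theorem~\ref{thm:alg} would turn Theorem~\ref{thm:main} into a dichotomy between $\mathsf{P}$ and $\NP$-complete.

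\end{document}
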